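\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cov}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\flux}{flux}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Cover times for geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the time that a geodesic needs to become $r$-dense in a closed $n$-dimensional manifold with negative curvature, or more generally with Anosov geodesic flow. For the Liouville measure, this time is almost surely equivalent to an explicit multiple of $r^{1-n}|\log r|$. We compute the next two terms of its expansion and prove that the fluctuations follow the Gumbel law. We obtain the same law for the largest ball missed by a random closed geodesic. The proofs rest on projecting balls of the manifold onto the base of a suspension flow.
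\end{abstract}

\maketitle

\section{Introduction}
\subsection{Recurrence and cover times}
Quantitative recurrence relates the time an orbit needs to return to a small ball to the measure of this ball (e.g.\ \cite{BS}). Rousseau \cite{Rou} developed this theory for observations of flows. He projects the target along the orbits onto the base of a suspension flow, and uses mixing only on the base. In this way he showed that a typical geodesic of a closed negatively curved $n$-manifold returns within distance $r$ of its starting point after a time $r^{1-n+o(1)}$.

The cover time is the time needed to visit \emph{all} the balls of radius $r$, and it is much less understood. Jurga and Todd \cite{JT} estimated its mean for expanding interval maps, with a logarithmic gap between the upper and lower bounds. Its almost sure exponent was found by B\'ar\'any, Jurga and Kolossv\'ary \cite{BJK} for the chaos game and by Zhao \cite{Zhao} for $\psi$-mixing systems. See \cite{Sha,JT2} for recent developments.

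For closed hyperbolic surfaces, Basmajian, Parlier and Souto \cite{BPS} constructed $r$-dense closed geodesics of length $O(r^{-1}|\log r|)$. Athreya, Lalley, Sapir and Wroten \cite{ALSW} proved that a long random geodesic on such a surface looks locally like a Poisson line process. This describes the typical components of the complement of the geodesic, whereas the cover time is decided by the largest one.

Sharper results are available for random models. The leading term of the cover time is known for Brownian motion on compact manifolds \cite{DPR,DPRZ}. Gumbel fluctuations were proved by Janson \cite{Jan} for coverings by independent small sets, by Belius \cite{Bel} for the random walk on discrete tori of dimension at least three, and by Chenavier and Hemsley \cite{CH} for the largest inradius in a planar Poisson line tessellation. For Poisson cylinders in $\R^n$, Broman and Mussini \cite{BM} obtained the Gumbel law for well separated finite sets, and the leading term for sets of positive box dimension.

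It is natural to ask for the exact asymptotics and the limit law of the cover time of a geodesic. We determine both, in every dimension and in variable curvature. To our knowledge, even the leading term was unknown for hyperbolic surfaces. We use the projection method of \cite{Rou}, which has to be made uniform in the centres of the balls and precise enough to give equivalents of probabilities of polynomial size in $r$.

\subsection{Statement of the principal results}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq2$ and volume $V$. We assume throughout that its geodesic flow $\varphi_t$ on $T^1M$ is Anosov, as it is when the curvature is negative. Let $m$ be the Liouville probability measure, $\Pi:T^1M\to M$ the projection, and $\gamma_v(t)=\Pi(\varphi_tv)$.

\begin{definition}
The covering radius of a compact set $\Gamma\subset M$ is $R(\Gamma)=\max_{p\in M}d(p,\Gamma)$, and $\Gamma$ is $r$-dense if $R(\Gamma)\leq r$. For $v\in T^1M$ we put
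\[R_T(v)=R(\gamma_v[0,T])\qquad\text{and}\qquad\cov_r(v)=\inf\{T\geq0:R_T(v)\leq r\},\]
and we call $\cov_r(v)$ the cover time.
\end{definition}

Let $\omega_k$ be the volume of the unit ball of $\R^k$, and set
\[\lambda_r=\frac{\omega_{n-1}r^{n-1}}{V},\qquad\chi_n=\omega_n\left(\frac{(n-1)\,\omega_{n-1}}{2n\,\omega_n}\right)^n.\]
Thus $\chi_2=1/(4\pi)$ and $\chi_3=\pi/48$. The centring terms are
\begin{align*}
a_r&=n|\log r|+n\log(n|\log r|)+\log(\chi_nV),\\
\beta_T&=\frac n{n-1}\log\frac{\omega_{n-1}T}{V}+\frac{n(n-2)}{n-1}\log\left(\frac{n\log T}{n-1}\right)+\log(\chi_nV).
\end{align*}

\begin{theorem}\label{thmain}
For every $z\in\R$,
\[\lim_{r\to0}m\left(\lambda_r\cov_r-a_r\leq z\right)=\lim_{T\to\infty}m\left(\frac{\omega_{n-1}}VTR_T^{n-1}-\beta_T\leq z\right)=e^{-e^{-z}}.\]
\end{theorem}

We also control the tails, which gives the mean and the almost sure behaviour.

\begin{theorem}\label{thtail}
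There are $C,c>0$ such that $m(|\lambda_r\cov_r-a_r|>z)\leq Ce^{-cz}$ for all $z\geq0$ and all small $r$. Moreover, if $\gamma_E$ is Euler's constant,
\[\int\cov_r\,dm=\frac{a_r+\gamma_E+o(1)}{\lambda_r},\]
and for $m$-almost every $v$,
\[\lim_{r\to0}\frac{r^{n-1}\cov_r(v)}{|\log r|}=\frac{nV}{\omega_{n-1}}.\]
\end{theorem}

For a closed geodesic $\gamma$, let $|\gamma|$ be its length and $J(\gamma)$ the Jacobian of $d\varphi_{|\gamma|}$ on the unstable space at a point of its orbit.

\begin{theorem}\label{thclosed}
Choose $\gamma$ among the primitive closed geodesics with length in $(T-1,T]$, with probability proportional to $1/J(\gamma)$. Then for every $z\in\R$,
\[\lim_{T\to\infty}\mathbb P\left(\frac{\omega_{n-1}}VTR(\gamma)^{n-1}-\beta_T\leq z\right)=e^{-e^{-z}}.\]
If $M$ is locally symmetric with negative curvature, the same holds when $\gamma$ is chosen uniformly.
\end{theorem}

For surfaces the formulas simplify.

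\begin{corollary}
On a closed hyperbolic surface of area $V$, almost every geodesic becomes $r$-dense at time $(1+o(1))\,Vr^{-1}|\log r|$. If $\gamma$ is a uniformly chosen primitive closed geodesic with length in $(T-1,T]$, then
\[\frac{2T}VR(\gamma)-2\log T+\log(\pi V)\]
converges in distribution to the Gumbel law.
\end{corollary}

In Section~\ref{secunv} we state an estimate for the probability that finitely many given balls are all missed. In Section~\ref{secgum} we deduce Theorems~\ref{thmain} and~\ref{thtail} from it. Section~\ref{secsusp} reduces the estimate to one on the base of a suspension flow, and Section~\ref{secclosed} treats closed geodesics. The estimate on the base is proved in the last two sections.

\section{Unvisited points}\label{secunv}
We always write $\Lambda=\lambda_rT$. The letters $C,c$ denote positive constants which may change from line to line, and $du$ is the uniform probability measure on a unit sphere. A point $p$ is \emph{unvisited} if $d(p,\gamma_v[0,T])>r$. For $S\subset M$, let $U_{r,T}(S)$ be the set of vectors $v$ for which every point of $S$ is unvisited.

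Nearby balls tend to be hit at the same time, and their joint effect is measured by the mean size of their shadow. For a nonempty finite set $Y\subset\R^n$ put
\[W(Y)=\frac1{\omega_{n-1}}\int_{S^{n-1}}\vol_{n-1}\{y\in u^\perp:d(y,P_uY)\leq1\}\,du,\]
where $P_u$ is the orthogonal projection onto $u^\perp$. Note that $1\leq W(Y)\leq|Y|$.

\begin{definition}
A cluster is a nonempty finite set $S_i\subset M$ together with a point $p_i$ such that $S_i\subset B(p_i,r^{3/4})$. Let $\delta\geq r|\log r|^2$. A $(k,\delta)$-configuration is a union $S$ of clusters $S_i$ at mutual distances at least $\delta$, with at most $k$ points in all. For a single cluster we take $\delta=\infty$. We put
\[W_r(S)=\sum_iW\left(r^{-1}\exp_{p_i}^{-1}S_i\right).\]
\end{definition}

The following theorem contains all the dynamics needed for Theorems~\ref{thmain} and~\ref{thtail}. It will be proved in Sections~\ref{secsusp}, \ref{secpass} and~\ref{secbase}.

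\begin{theorem}\label{thavoid}
Fix $k,A\geq1$. For small $r$, uniformly over all $(k,\delta)$-configurations $S$ and all $T$ with $1\leq\Lambda\leq A|\log r|$,
\begin{equation}\label{eqavoid}
m(U_{r,T}(S))=\exp\left(-\Lambda W_r(S)+O\left(r^{1/8}+r\Lambda/\delta\right)\right).
\end{equation}
Moreover, $m(U_{r,T}(\{p\}))\leq Ce^{-c\Lambda}$ for all $p\in M$ and all $T\geq0$, with $C,c$ depending only on $M$.
\end{theorem}

We need two elementary properties of $W$. Put
\[w(Y)=(n-1)\int_{S^{n-1}}\max_{y\in Y}\langle y,u\rangle\,du.\]

\begin{lemma}\label{lemW}
As $t\to0^+$, we have $W(tY)=1+t\,w(Y)+O(t^2)$, uniformly for $Y$ in a fixed ball. For two points, $W(\{y,y'\})\geq1+c\min(|y-y'|,1)$.
\end{lemma}
\begin{proof}
For small $t$, the union of the unit balls of $u^\perp$ centred on $tP_uY$ is star-shaped about $0$. Its radial function in the direction $e\in u^\perp$ is $1+t\max_{y\in Y}\langle y,e\rangle+O(t^2)$. Its volume is $\omega_{n-1}$ times the mean over $e$ of the $(n-1)$-th power of this function. After averaging over $u$, the vector $e$ is uniform on $S^{n-1}$, which gives the expansion.

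Two unit balls of $\R^{n-1}$ whose centres are at distance $s$ have a union of volume at least $\omega_{n-1}+c\min(s,1)$. Since $|P_u(y-y')|\geq|y-y'|/2$ for a fixed proportion of the directions $u$, the second statement follows.
\end{proof}

\section{The Gumbel law via Poisson hyperplanes}\label{secgum}
Both limits in Theorem~\ref{thmain} come from one statement. Put
\[\Theta(r,T)=\chi_nV(\Lambda/r)^ne^{-\Lambda}.\]

\begin{theorem}\label{ththeta}
If $r\to0$ and $\Lambda\to\infty$ in such a way that $\Theta(r,T)\to\theta\in(0,\infty)$, then $m(R_T\leq r)\to e^{-\theta}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmain}]
We have $\{\cov_r\leq T\}=\{R_T\leq r\}$. If $\Lambda=a_r+z$, then $\Lambda\sim n|\log r|$ and $\Theta\to e^{-z}$. If $\Lambda=\beta_T+z$, we substitute $r^{n-1}=V\Lambda/(\omega_{n-1}T)$ and again find $\Theta\to e^{-z}$.
\end{proof}

The proof of Theorem~\ref{ththeta} is a version of the double sum method of Pickands \cite{Pic}. It is guided by the classical picture in which the last holes of a random covering are cells of a Poisson hyperplane tessellation (see \cite{Ald}). This tessellation enters only through the next lemma. For an integer $L\geq1$, let
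\[Q=L^{-1}\Z^n\cap[0,L]^n,\qquad h_L=\sum_{\emptyset\neq Y\subset Q}(-1)^{|Y|+1}e^{-w(Y)}.\]

\begin{lemma}\label{lemcells}
We have $h_L/L^n\to\chi_n$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Consider the Poisson process of hyperplanes $\{y:\langle y,u\rangle=s\}$ with intensity $a\,du\,ds$ on $S^{n-1}\times\R$. Its cells are bounded, and the cells and the vertices both have density $\omega_n(a\omega_{n-1}/(n\omega_n))^n$ per unit volume \cite[Section 10.3]{SW}. We take $a=(n-1)/2$, so that this density is $\chi_n$.

The mean number of hyperplanes meeting the convex hull of $Y$ is then $w(Y)$. Hence $e^{-w(Y)}$ is the probability that $Y$ lies in a single cell. The sum of $(-1)^{|Y|+1}$ over the nonempty subsets of a nonempty finite set is $1$. Therefore $h_L$ is the mean number of cells meeting $Q$.

Hyperplanes in general position cut the open cube $(0,L)^n$ into $1+N_1+\dots+N_n$ pieces, where $N_i$ counts the sets of $i$ hyperplanes whose intersection meets the cube. The mean of $N_i$ is $O(L^i)$, and that of $N_n$ is $\chi_nL^n$. This gives the upper bound.

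The cells with inradius larger than $\sqrt n/L$ and diameter smaller than $\sqrt L$ have a density which tends to $\chi_n$. Such a cell meets $Q$ when its centre of mass lies in $[\sqrt L,L-\sqrt L]^n$. This gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ththeta}]
Put $\eps=r/\Lambda$ and $\delta=r|\log r|^2$. The hypothesis gives $\Lambda\sim n|\log r|$ and $\eps^{-n}e^{-\Lambda}\to\theta/(\chi_nV)$. We fix a large $L$ and let $r\to0$. The constants below do not depend on $L$ and are locally uniform in $\theta$.

\emph{Step 1: boxes.} Let $\zeta>0$. By Vitali's theorem there are finitely many disjoint closed balls of radius at most $\zeta$ and total volume at least $V-\zeta$. In normal coordinates on each ball, take the cubes of side $L\eps$ which are centred on $(L+\sqrt L)\eps\Z^n$ and contained in the ball. Letting $\zeta\to0$ slowly enough as $r\to0$, we obtain boxes $K_\alpha=\iota_\alpha([0,L]^n)$ with the following properties.
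\begin{enumerate}
\item For a suitable isometric identification of $T_{\iota_\alpha(0)}M$ with $\R^n$, we have $\exp_{\iota_\alpha(0)}^{-1}\iota_\alpha(y)=\eps(y+o(1))$, uniformly in $\alpha$ and $y$.
\item The boxes are at mutual distances at least $\eps\sqrt L/2$.
\item Their number is $(V+o(1))\,\eps^{-n}(L+\sqrt L)^{-n}$.
\item The complement of their union is covered by $CL^{-1/2}\eps^{-n}$ balls of radius $\eps$.
\end{enumerate}
For (4), note that the $\eps$-neighbourhood of this complement has volume at most $CL^{-1/2}$. Let $E_\alpha$ be the event that some point of $\iota_\alpha(Q)$ is unvisited, and let $X=\sum_\alpha\one_{E_\alpha}$. The $k$-th factorial moment of $X$ is
\[M_k=\sum m(E_{\alpha_1}\cap\dots\cap E_{\alpha_k}),\]
where the sum runs over ordered tuples of distinct indices.

\emph{Step 2: distant boxes.} Suppose that the $k$ boxes are at mutual distances at least $\delta$. By inclusion and exclusion,
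\[\one_{E_\alpha}=\sum_{\emptyset\neq Y\subset Q}(-1)^{|Y|+1}\one_{U_{r,T}(\iota_\alpha Y)}.\]
By (1) and Lemma~\ref{lemW}, $\Lambda W_r(\iota_\alpha Y)=\Lambda+w(Y)+o(1)$. We expand the product of the $k$ indicators and apply \eqref{eqavoid} to each of the finitely many terms. This gives, uniformly,
\[m(E_{\alpha_1}\cap\dots\cap E_{\alpha_k})=e^{-k\Lambda}(h_L^k+o(1)).\]
A proportion $1-o(1)$ of all tuples are of this kind. By (3), their contribution to $M_k$ tends to $\theta_L^k$, where
\[\theta_L=\frac{\theta\,h_L}{\chi_n(L+\sqrt L)^n}.\]

\emph{Step 3: close boxes.} In any other tuple, join two boxes when their distance is less than $\delta$, and consider the connected components. In each component with several boxes, keep only a pair of boxes at maximal distance. Write this distance as $D\eps$, so that $\sqrt L/2\leq D\leq C_k\Lambda^3$.

If all the events $E_{\alpha_i}$ occur, each remaining box contains an unvisited grid point. These points form a $(k,\delta)$-configuration whose clusters have one or two points. By \eqref{eqavoid} and Lemma~\ref{lemW}, the probability is at most twice a product over the components. The factor of a single box is $|Q|e^{-\Lambda}$, and the factor of any other component is $|Q|^2e^{-\Lambda-c\min(D,\Lambda)}$.

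We now sum over the positions of the boxes, one component at a time. A single box contributes at most $C|Q|$. At most $C(j+L)^n$ boxes lie within distance $(j+1)\eps$ of a given one, so any other component contributes at most
\[C_k|Q|^2\sum_{\sqrt L/2-1\leq j\leq C_k\Lambda^3}(j+L)^{nk}e^{-c\min(j,\Lambda)}\leq C_kL^{C_k}e^{-c\sqrt L/4}+o(1).\]
There is at least one component of the second kind, and $|Q|=(L^2+1)^n$. With Step 2 and Lemma~\ref{lemcells}, we obtain
\[\lim_{L\to\infty}\limsup_{r\to0}|M_k-\theta^k|=0\qquad\text{for every }k.\]
Bonferroni's inequalities give $|m(X=0)-\sum_{j<k}(-1)^jM_j/j!|\leq M_k/k!$. Hence, locally uniformly in $\theta$,
\begin{equation}\label{eqgrid}
\lim_{L\to\infty}\limsup_{r\to0}|m(X=0)-e^{-\theta}|=0.
\end{equation}

\emph{Step 4: from the grid to the manifold.} Since $R_T\leq r$ implies $X=0$, we get $\limsup m(R_T\leq r)\leq e^{-\theta}$.

Conversely, every point of $K_\alpha$ is within $n\eps/L$ of $\iota_\alpha(Q)$. If $X=0$ and $R_T>r+n\eps/L$, there is thus an unvisited point outside the boxes. The centre of one of the balls in (4) is then at distance more than $r-\eps$ from $\gamma_v[0,T]$. Since $\lambda_{r-\eps}T\geq\Lambda-n$, \eqref{eqavoid} gives
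\[m(R_T\leq r+n\eps/L)\geq m(X=0)-CL^{-1/2}.\]
We apply this inequality and \eqref{eqgrid} with $r$ replaced by $r'=r-2n\eps/L$. The corresponding scale $\eps'$ is equivalent to $\eps$, so $r'+n\eps'/L\leq r$. Also $\Theta(r',T)\to\theta e^{2n(n-1)/L}$. Letting $L\to\infty$, we get $\liminf m(R_T\leq r)\geq e^{-\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thtail}]
Put $Z_r=\lambda_r\cov_r-a_r$ and, in this proof, $\eps=r/|\log r|$. Let $\mathcal N$ be a maximal $\eps$-separated subset of $M$, so that $|\mathcal N|\asymp e^{a_r}$.

For the upper tail, take $\Lambda=a_r+z$. If $Z_r>z$, then $v\in U_{r-\eps,T}(\{p\})$ for some $p\in\mathcal N$. The last statement of Theorem~\ref{thavoid} bounds the probability of this by $Ce^{a_r-cz}$, which is at most $Ce^{-cz/2}$ when $z\geq A|\log r|$ and $A$ is a large constant. For $z\leq A|\log r|$ we have $\lambda_{r-\eps}T\geq\Lambda-C$, and \eqref{eqavoid} gives the bound $Ce^{-z}$.

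For the lower tail, take $\Lambda=a_r-z$ with $0\leq z\leq|\log r|$, so that $\Lambda\geq|\log r|$. Let $X$ be the number of unvisited points of $\mathcal N$. Its mean is
\[\overline X=|\mathcal N|e^{-\Lambda}(1+O(r^{1/8}))\asymp e^z.\]
Two points at distance $s<r|\log r|^2$ are both unvisited with probability at most $C\exp(-\Lambda-c\min(s/\eps,|\log r|))$. These pairs contribute at most $C\overline X$ to the second moment. For larger $s$, the probability is $e^{-2\Lambda}(1+O(r^{1/8}+r\Lambda/s))$. Since $n\geq2$, the sum of $1/s$ over these pairs is $O(|\mathcal N|^2)$. The variance of $X$ is therefore at most $C\overline X+Cr^{1/8}\overline X^2$, and
\[m(Z_r\leq-z)\leq m(X=0)\leq Ce^{-z}+Cr^{1/8}\leq Ce^{-z/8}.\]
As $Z_r\geq-a_r\geq-C|\log r|$, monotonicity extends this to all $z\geq0$, with a smaller exponent.

The variables $Z_r$ are thus uniformly integrable, and their means tend to the mean $\gamma_E$ of the Gumbel law. Finally, let $r_j=e^{-\sqrt j}$. By the Borel--Cantelli lemma, almost surely $|Z_{r_j}|\leq j^{1/4}$ for all large $j$. Since $\cov_r$ is monotone in $r$ and $r_{j+1}/r_j\to1$, the almost sure limit follows.
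\end{proof}

\section{Unvisited points via suspension flows}\label{secsusp}
We recall the symbolic model of the geodesic flow \cite{Bow,BR}. There are a mixing two-sided subshift of finite type $(\Sigma,\sigma)$, a H\"older function $\tau:\Sigma\to(0,\infty)$ and a H\"older map $\pi:\Sigma\to T^1M$ such that $\varphi_{\tau(x)}\pi x=\pi\sigma x$. Let $-f(x)$ be the logarithm of the unstable Jacobian of $\varphi_{\tau(x)}$ at $\pi x$. The function $f$ is H\"older and has zero pressure. Let $\mu$ be its Gibbs measure, and put $\bar\tau=\int\tau\,d\mu$.

Let $\Phi_t$ be the suspension flow on $\Sigma_\tau=\{(x,s):0\leq s<\tau(x)\}$, with the measure $\nu=\bar\tau^{-1}\mu\otimes\mathrm{Leb}$. The map $(x,s)\mapsto\varphi_s\pi x$ is a measurable isomorphism from $(\Phi,\nu)$ to $(\varphi,m)$. In particular $(\Phi,\nu)$ is mixing.

We write $\tau_N$ and $f_N$ for Birkhoff sums, with $\tau_{-N}=-\tau_N\circ\sigma^{-N}$. For some $\vartheta\in(0,1)$, the following standard properties hold.
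\begin{enumerate}
\item[(G1)] We have $\mu[x_0\dots x_{N-1}]\asymp e^{f_N(x)}$. If $\sigma^Nx=x$, then
\[\mu[x_{-k}\dots x_{N+k}]=e^{f_N(x)+O(\vartheta^k)}\mu[x_{-k}\dots x_k].\]
\item[(G2)] If $E$ depends on the coordinates $i\leq j$ and $F$ on the coordinates $i\geq j+\ell$, then $\mu(E\cap F)\leq(1+C\vartheta^\ell)\mu(E)\mu(F)$ for $\ell\geq1$.
\item[(G3)] We have $\mu(|\tau_N-N\bar\tau|>N^{3/4})\leq Ce^{-c\sqrt N}$.
\end{enumerate}
For (G1) and (G2) see \cite[Chapter 1]{BowLN}. The second part of (G1) holds because $f$ is cohomologous to the H\"older function $\log\mu(x_0\,|\,x_1x_2\dots)$. Property (G3) is a case of the concentration inequality in \cite{CG}.

Following \cite{Rou}, we project the target onto the base. Put
\[I(x)=\gamma_{\pi x}[0,\tau(x)],\qquad D_S(x)=d(I(x),S).\]
The projected target is $\{D_S\leq r\}$. From now on we set
\[\ell=\lceil|\log r|^2\rceil,\qquad b=\lceil r^{-1/2}\rceil.\]
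By H\"older continuity, for small $r$ the Hausdorff distance satisfies
\begin{equation}\label{eqholder}
d_H(I(x),I(y))\leq r^2\qquad\text{if }x_i=y_i\text{ for }|i|\leq\ell.
\end{equation}

Theorem~\ref{thavoid} is a consequence of the following estimate on the base, proved in Section~\ref{secbase}.

\begin{theorem}\label{thbase}
Fix $k$. For small $r$, uniformly over all $(k,\delta)$-configurations $S$ and all $N\geq0$, the quantity $u_N=\mu\{D_S\circ\sigma^j>r\text{ for }0\leq j<N\}$ satisfies
\[\log u_N=-N\bar\tau\lambda_r\left(W_r(S)+O(r^{1/3}+r/\delta)\right)+O(r^{1/2}).\]
Moreover, $\mu\{D_S\leq r\}\leq C\lambda_r$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thavoid}]
By invariance of $\mu$,
\[m(U_{r,T}(S))=\frac1{b\bar\tau}\int_\Sigma\int_0^{\tau_b(x)}\one\{d(\gamma_{\pi x}[s,s+T],S)>r\}\,ds\,d\mu(x).\]
Since $\Lambda\geq1$, we have $T\geq c/r$ and $b\leq C\sqrt T$. Put $N_\pm=\lfloor T/\bar\tau\pm T^{4/5}\rfloor$ and apply (G3) with $N=b,N_-,N_+$. Outside a set of measure $\eta_r\leq C\exp(-cr^{-1/4})$, we have $\tau_b/(b\bar\tau)=1+O(r^{1/8})$ and
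\[[\tau_b,\tau_{N_-}]\subset[s,s+T]\subset[0,\tau_{N_+}]\qquad\text{for }0\leq s\leq\tau_b.\]
Hence
\[(1-Cr^{1/8})u_{N_+}-C\eta_r\leq m(U_{r,T}(S))\leq(1+Cr^{1/8})u_{N_--b}+C\eta_r.\]
Now $\lambda_rT^{4/5}=O(r^{1/5}|\log r|)$. By Theorem~\ref{thbase}, both $u_{N_+}$ and $u_{N_--b}$ have the form of the right side of \eqref{eqavoid}. They exceed a fixed power of $r$, so $\eta_r$ is negligible and \eqref{eqavoid} follows.

For arbitrary $T$ and $0\leq s<\tau(x)$, the arc $\gamma_{\pi x}[s,s+T]$ contains $I(\sigma^jx)$ for $1\leq j<\lfloor T/\max\tau\rfloor$. Theorem~\ref{thbase} with $S=\{p\}$ then gives the last statement.
\end{proof}

\section{Closed geodesics}\label{secclosed}
We compare periodic orbits with typical ones. For this we combine the counting argument of Margulis \cite{Mar} with an averaging device going back to Eagleson \cite{Eag}.

Fix $0<\alpha<\frac12\min\tau$. Consider the pairs $(N,x)$ with $\sigma^Nx=x$ and $|\tau_N(x)-T|<\alpha$. Let $P_T$ be the measure which gives such a pair the mass
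\[\frac{\bar\tau}{\alpha^2}\,e^{f_N(x)}\,(\alpha-|\tau_N(x)-T|).\]
We say that $(y,s)\in\Sigma_\tau$ \emph{shadows} $(N,x)$ if $y_i=x_i$ for $0\leq i\leq N$.

\begin{lemma}\label{lemtransfer}
The total mass of $P_T$ tends to $1$. Suppose that the sets $E_T\subset\Sigma_\tau$ satisfy $\nu(E_T)\to g$ and $\nu(E_T\triangle\Phi_{-t}E_T)\to0$ for every $t$. Let $\widehat E_T$ be the set of pairs shadowed by a point of $E_T$. Then $\liminf P_T(\widehat E_T)\geq g$.
\end{lemma}
\begin{proof}
We first show that for every measurable $B\subset\Sigma_\tau$,
\begin{equation}\label{eqends}
\nu(B\cap E_T\cap\Phi_{-T}B)\to g\,\nu(B)^2.
\end{equation}
For fixed $K$, invariance and the hypothesis show that the left side equals $\int_{E_T}F_{K,T}\,d\nu+o(1)$, where
\[F_{K,T}=\frac1K\int_0^K(\one_B\circ\Phi_t)(\one_B\circ\Phi_{T+t})\,dt.\]
By mixing, as $T\to\infty$ the mean of $F_{K,T}$ tends to $\nu(B)^2$, and its second moment tends to $K^{-2}\int_0^K\int_0^K\nu(B\cap\Phi_{t-t'}B)^2\,dt\,dt'$. The last quantity tends to $\nu(B)^4$ as $K\to\infty$. This proves \eqref{eqends}.

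Let $0<\eta<\alpha$. Choose $k$ so that the error $O(\vartheta^k)$ in (G1) is at most $\eta$, and so that $\tau_N$ varies by at most $\eta$ on each cylinder with coordinates $[-k,N+k]$. Let $G$ be a cylinder with coordinates $[-k,k]$, and put $B=G\times[0,\alpha-\eta)$.

A point $(y,s)\in B$ lies in $\Phi_{-T}B$ exactly when, for some $N$, we have $\sigma^Ny\in G$ and $s+T-\tau_N(y)\in[0,\alpha-\eta)$. The set $G\cap\sigma^{-N}G$ is the disjoint union of the cylinders $[x_{-k}\dots x_{N+k}]$ over the points $x\in G$ with $\sigma^Nx=x$. For $y$ in such a cylinder, the admissible values of $s$ form a set of length
\[(\alpha-\eta-|\tau_N(y)-T|)_+\leq(\alpha-|\tau_N(x)-T|)_+.\]
By (G1),
\[\nu(B\cap E_T\cap\Phi_{-T}B)\leq e^\eta\mu(G)\frac{\alpha^2}{\bar\tau^2}P_T(\widehat E_T\cap\{x\in G\}).\]
We use \eqref{eqends} with $\nu(B)=\mu(G)(\alpha-\eta)/\bar\tau$, divide by $\mu(G)$ and sum over $G$. This gives $\liminf P_T(\widehat E_T)\geq e^{-\eta}(1-\eta/\alpha)^2g$.

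With $E_T=\Sigma_\tau$ and $B=G\times[0,\alpha+\eta)$, the inequalities are reversed, and the upper limit of the total mass is at most $e^\eta(1+\eta/\alpha)^2$. It remains to let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thclosed}]
Define $r$ by $\Lambda=\beta_T+z$, and put $\theta=e^{-z}$ and $\eps=r/\Lambda$. For a pair $(N,x)$, let $\gamma_x$ be the corresponding closed geodesic, and let $\gamma_x'$ be the union of the arcs $I(\sigma^ix)$ for $\ell\leq i\leq N-\ell$. Writing $v=\varphi_s\pi y$, consider
\begin{align*}
E_T^1&=\{(y,s):R(\gamma_v[\sqrt T,T-\sqrt T])\leq r-r^2\},\\
E_T^2&=\{(y,s):R(\gamma_v[0,T])>r+r^2\}.
\end{align*}
We have $\Theta(r\pm r^2,T+O(\sqrt T))\to\theta$. By Theorem~\ref{ththeta}, the measures of these sets tend to $e^{-\theta}$ and $1-e^{-\theta}$. Each set and its translate by a fixed time lie between the two events obtained by shortening and lengthening the time interval by $\sqrt T$ at both ends. These two events have the same limiting measure, so Lemma~\ref{lemtransfer} applies. With \eqref{eqholder} it gives
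\begin{equation}\label{eqtwo}
\liminf P_T(R(\gamma_x)\leq r)\geq e^{-\theta},\qquad\liminf P_T(R(\gamma_x')>r)\geq1-e^{-\theta}.
\end{equation}

We claim that $P_T(R(\gamma_x)\leq r<R(\gamma_x'))\to0$. All pairs satisfy $N\asymp T$. By (G1) and (G3), outside a set of mass $o(1)$ they satisfy
\begin{equation}\label{eqN}
N=T/\bar\tau+O(T^{3/4}).
\end{equation}
Fix such an $N$ and an $\eps$-dense set of $O(\eps^{-n})$ points of $M$. If $R(\gamma_x)\leq r<R(\gamma_x')$, one of these points $p$ satisfies
\[\min_{|i|\leq\ell}D_{\{p\}}(\sigma^ix)\leq2r\qquad\text{and}\qquad\min_{4\ell\leq i\leq N-4\ell}D_{\{p\}}(\sigma^ix)>r-\eps.\]
Let $F_1$ be the union of the cylinders with coordinates $[-2\ell,2\ell]$ which meet the first event. Let $F_2$ be the union of those with coordinates $[3\ell,N-3\ell]$ which meet the second. By \eqref{eqholder} and Theorem~\ref{thbase}, applied with the radii $3r$ and $r-2\eps$, we have $\mu(F_1)\leq C\ell\lambda_r$ and $\mu(F_2)\leq Ce^{-\Lambda}$.

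A point of period $N$ is determined by its coordinates in $[-2\ell,N-2\ell)$. By (G1) and (G2), the sum of $e^{f_N(x)}$ over such points in $F_1\cap F_2$ is at most $C\mu(F_1)\mu(F_2)$. Summing over $p$ and $N$, we get the bound
\[CT^{3/4}\eps^{-n}\ell\lambda_re^{-\Lambda}\leq C\ell\Lambda T^{-1/4},\]
which tends to $0$. The claim and \eqref{eqtwo} show that $P_T(R(\gamma_x)\leq r)\to e^{-\theta}$.

It remains to pass from pairs to geodesics. We have $e^{f_j}\leq Ce^{-cj}$ and $\sum_{\sigma^jx=x}e^{f_j(x)}\leq C$, so the pairs for which $N$ is not the least period have exponentially small mass. Outside a proper closed invariant subset of $T^1M$ and its preimage, the coding is a bijection between closed orbits which preserves least periods \cite{Bow}. On these two exceptional sets the geometric potential has negative pressure, because its unique equilibrium state has full support. Their closed orbits of length $T+O(1)$ therefore have exponentially small total weight (see also \cite[Chapter 9]{PP}).

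Every other primitive closed geodesic $\gamma$, taken with an orientation, corresponds to $N$ pairs, each with $e^{f_N(x)}=1/J(\gamma)$. By \eqref{eqN} we obtain
\[T\sum_{\gamma:\,R(\gamma)\leq r}\frac{F(|\gamma|-T)}{J(\gamma)}\to e^{-\theta}\int F,\qquad T\sum_\gamma\frac{F(|\gamma|-T)}{J(\gamma)}\to\int F\]
for $F(t)=(\alpha-|t|)_+$. The same holds for the translates of $F$, since a bounded change of $T$ does not affect the limit of $\Theta$. As $\alpha$ is arbitrarily small, approximation from above and below extends these limits to every nonnegative Riemann integrable $F$ with compact support.

The choice $F=\one_{(-1,0]}$ proves the first statement. In the locally symmetric case, $J(\gamma)=e^{h|\gamma|}$ for a constant $h$, and we take $F(t)=e^{ht}\one_{(-1,0]}(t)$.
\end{proof}

\section{Passages and short returns}\label{secpass}
Fix $\rho\in(0,\frac12)$ such that $10\rho$ is less than the injectivity radius and $d(p,\cdot)^2$ has positive definite Hessian on $B(p,10\rho)$ for every $p$. The next lemma holds for all centres and all times. This is why points on short closed geodesics play no special role in our results.

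\begin{lemma}\label{lemtwo}
For all $p,p'\in M$, $r\leq\rho$, $\delta>0$ and $K\geq1$,
\[\int_{\delta\leq|t|\leq K}m\{v:\gamma_v(0)\in B(p,r),\ \gamma_v(t)\in B(p',r)\}\,dt\leq Cr^{2n}(\delta^{1-n}+K).\]
\end{lemma}
\begin{proof}
Since the flow is Anosov, $M$ has no conjugate points, and the vertical bundle is contained in $E^s\oplus E^u$ and meets each of $E^s$ and $E^u$ trivially \cite{Kli,Pat}. Let $o$ be a point of the universal cover. Let $A_u(t)$ be the differential of $u\mapsto\gamma_u(t)$ on the unit sphere at $o$, and put $j(\gamma_u(t))=|\det A_u(t)|$. In polar coordinates the volume is $n\omega_nj\,du\,dt$. We first check that
\begin{equation}\label{eqdist}
j(y)\asymp j(y')\qquad\text{if }d(o,y)\geq2\text{ and }d(y,y')\leq1.
\end{equation}

Let $\xi=\xi^s+\xi^u$ be a vertical vector at $u$. By transversality, $|\xi^u|\asymp|\xi|$, and $d\Pi$ distorts lengths in $E^u$ by a bounded factor. Hence $|A_u(t)\xi|\asymp|d\varphi_t\xi^u|$ for large $t$. By compactness and the absence of conjugate points, this holds for all $t\geq1$. It follows that $j(\gamma_u(t))$ is comparable to the unstable Jacobian of $\varphi_t$ at $u$, and that
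\[|d\varphi_s\xi|\leq Ce^{-c(t-s)}|A_u(t)\xi|\qquad\text{for }0\leq s\leq t.\]
Let $u,u'$ point towards $y,y'$, and let $t=d(o,y)$. Integrating the last inequality along the segment from $y$ to $y'$ gives $d(\varphi_su,\varphi_su')\leq Ce^{-c(t-s)}$ for $0\leq s\leq t-1$. The logarithm of the unstable Jacobian is the integral of a H\"older function along the orbit, so \eqref{eqdist} follows.

Now
\[\int_\delta^K\int\one\{\gamma_u(t)\text{ projects into }B(p',r)\}\,du\,dt=\frac1{n\omega_n}\sum_{\tilde p}\int_{B(\tilde p,r)}\frac{\one\{\delta\leq d(o,y)\leq K\}}{j(y)}\,dy,\]
where $\tilde p$ runs over the lifts of $p'$ in $B(o,K+1)$. A bounded number of lifts lie in $B(o,2)$. Each contributes at most $Cr^n\delta^{1-n}$, since $j(y)\geq c\,d(o,y)^{n-1}$ on $B(o,3)$.

By \eqref{eqdist}, any other lift contributes at most $Cr^n\int_{B(\tilde p,\rho)}j^{-1}$. The balls $B(\tilde p,\rho)$ are disjoint, and $\int_{B(o,K+2)}j^{-1}=n\omega_n(K+2)$. The total is thus at most $Cr^n(\delta^{1-n}+K)$. We integrate over $o$ in a lift of $B(p,r)$, and treat negative times by symmetry.
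\end{proof}

For $u\in T^1_pM$ and $y\in u^\perp$ with $|y|<\rho$, let $v(u,y)$ be the parallel transport of $u$ along the radial geodesic to $\exp_py$. These vectors form a hypersurface $H_p$. It consists of the unit vectors over $B(p,\rho)$ at which $t\mapsto d(p,\gamma_v(t))^2$ has zero derivative. By convexity, $H_p$ is transverse to the flow, and two crossings of $H_p$ by an orbit are at least $9\rho$ apart in time.

On the flow box $\{\varphi_tv:v\in H_p,\ |t|<4\rho\}$ we can therefore write $m=\flux\otimes\,dt$. At $y=0$ and $t=0$, the differential of $(u,y,t)\mapsto\varphi_tv(u,y)$ is an isometry for the Sasaki metric. Hence
\begin{equation}\label{eqflux}
d\flux=V^{-1}(1+O(|y|))\,du\,dy.
\end{equation}
For a Borel set $H\subset H_p$, we compute the frequency of the crossings of $H$ by a typical orbit in two ways, using the ergodic theorem for $\varphi$ and for $\sigma$. This gives
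\begin{equation}\label{eqkac}
\int_\Sigma\#\{t\in[0,\tau(x)):\varphi_t\pi x\in H\}\,d\mu(x)=\bar\tau\flux(H).
\end{equation}

Let $S=\bigcup S_i$ be a $(k,\delta)$-configuration. Replacing $\delta$ by $\min(\delta,\rho)$ does not change the error term in Theorem~\ref{thbase}, so we assume $\delta\leq\rho$. For $|r'-r|\leq r^2$ put
\[H_i=\{v\in H_{p_i}:d(\gamma_v[-\rho,\rho],S_i)\leq r'\}.\]
A \emph{passage} of the orbit of $v$ is a pair $(t,i)$ with $\varphi_tv\in H_i$. Within time $\rho$ of a passage, the geodesic comes within distance $r'$ of $S$. Conversely, if $d(\gamma_v(t),S_i)\leq r'$, then the closest approach to $p_i$ during $[t-\rho,t+\rho]$ is a passage.

For $K\geq1$, let $H_i^K$ be the set of $v\in H_i$ which have a passage $(t,i')\neq(0,i)$ with $0\leq t\leq K$.

\begin{lemma}\label{lemflux}
Uniformly in $S$, $r'$ and $K$,
\[\sum_i\flux(H_i)=\lambda_r\left(W_r(S)+O(r^{1/2})\right),\qquad\sum_i\flux(H_i^K)\leq C\lambda_r\left(\frac r\delta+Kr\right).\]
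\end{lemma}
\begin{proof}
If $v(u,y)\in H_i$, then $|y|\leq2r^{3/4}$. In normal coordinates on $B(p_i,10r^{3/4})$, the geodesic of $v(u,y)$ is $y+tu+O(r^{3/2})$, and distances differ from Euclidean ones by $O(r^{3/2})$. So for $|y|\leq2r^{3/4}$,
\[d(\gamma_{v(u,y)}[-\rho,\rho],S_i)=d(y,P_u\exp_{p_i}^{-1}S_i)+O(r^{3/2}).\]
Changing the radius $r$ of at most $k$ balls of $u^\perp$ by $O(r^{3/2})$ changes the volume of their union by $O(r^{n-1/2})$. The first estimate now follows from \eqref{eqflux}.

Let $v\in H_i^K$. There are points $p,p'\in S$ and times $s,s'$ with $|s|\leq\rho$ such that
\[d(\gamma_v(s),p)\leq r',\qquad d(\gamma_v(s'),p')\leq r',\qquad\delta/2\leq|s'-s|\leq K+2\rho.\]
The lower bound on $|s'-s|$ comes from the distance between the clusters if $i'\neq i$, and from the spacing of the crossings if $i'=i$. Consider the pairs $(a,t)$ with $|a|<2\rho$ and $\delta/4\leq|t|\leq K+2$ such that $\gamma_v(a)\in B(p,3r)$ and $\gamma_v(a+t)\in B(p',3r)$. They form a set of area at least $r^2$.

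We integrate over $v$, sum over $p,p'$ and apply Lemma~\ref{lemtwo}. This gives
\[r^2\flux(H_i^K)\leq Cr^{2n}(\delta^{1-n}+K),\]
which implies the second estimate since $n\geq2$.
\end{proof}

\section{The estimate on the base}\label{secbase}
We cut the orbit into blocks, as is usual for hitting times of mixing processes (e.g.\ \cite{GS}). The probabilities are too small for additive errors to be allowed, so for the lower bound we use the induction familiar from the Lov\'asz local lemma.

\begin{proof}[Proof of Theorem~\ref{thbase}]
\emph{Step 1: one block.} For $|r'-r|\leq r^2$, let $q(r')$ be the $\mu$-measure of the event that $D_S\circ\sigma^j\leq r'$ for some $0\leq j<b$. Fix an integer $j_0>\rho/\min\tau$. The event implies that the orbit of $\pi x$ has a passage during $[\tau_{-j_0},\tau_{b+j_0})$. By \eqref{eqkac},
\[q(r')\leq(b+2j_0)\,\bar\tau\sum_i\flux(H_i).\]
The same argument with $1$ in place of $b$ gives $\mu\{D_S\leq r\}\leq C\lambda_r$.

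Conversely, the event occurs as soon as there is a passage during $[\tau_{j_0},\tau_{b-j_0})$. Take $K=b\max\tau$. At most one passage $(t,i)$ in this interval satisfies $\varphi_t\pi x\notin H_i^K$. By \eqref{eqkac} again,
\[q(r')\geq(b-2j_0)\,\bar\tau\sum_i\flux(H_i\setminus H_i^K).\]
Lemma~\ref{lemflux} now yields
\begin{equation}\label{eqq}
q(r')=b\bar\tau\lambda_r\left(W_r(S)+O(r^{1/2}+r/\delta)\right).
\end{equation}

\emph{Step 2: cylinders.} Among the cylinders with coordinates $[-\ell,\ell]$, let $F^-$ be the union of those contained in $\{D_S\leq r\}$, and $F^+$ the union of those which meet it. By \eqref{eqholder},
\[\{D_S\leq r-r^2\}\subset F^-\subset\{D_S\leq r\}\subset F^+\subset\{D_S\leq r+r^2\}.\]
It is enough to prove the estimate for $\tilde u_N=\mu\{\sigma^jx\notin F\text{ for }0\leq j<N\}$, where $F$ is either $F^-$ or $F^+$.

The number $q=1-\tilde u_b$ satisfies \eqref{eqq}. In particular $q\asymp b\lambda_r$ and $q=O(r^{1/2})$. Let $\psi=C\vartheta^\ell$ be the error in (G2), which is smaller than any power of $r$. Property (G2) applies to events defined by the visits to $F$ during two ranges of times separated by at least $3\ell$.

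\emph{Step 3: upper bound.} We keep blocks of length $b$ separated by gaps of length $3\ell$. By (G2),
\[\tilde u_N\leq\big((1+\psi)(1-q)\big)^{\lfloor N/(b+3\ell)\rfloor}.\]
Since $\ell/b$ and $\psi/q$ are $O(r^{1/3})$, we get
\[\log\tilde u_N\leq-\frac{Nq}b\left(1-Cr^{1/3}\right)+q.\]

\emph{Step 4: lower bound.} Put $s_j=\tilde u_{jb}$ and $q'=q(1+\psi)(1+4q)$. For small $r$ we have $q'\leq2q\leq\frac12$. We show by induction that $s_{j+1}\geq(1-q')s_j$. This is clear for $j=0$.

For $j\geq1$, the difference $s_j-s_{j+1}$ is the probability that the first $j$ blocks contain no visit and the next one contains a visit. We drop the condition on the $j$-th block, whose length is $b\geq3\ell$, and apply (G2). With the induction hypothesis this gives
\[s_j-s_{j+1}\leq(1+\psi)\,q\,s_{j-1}\leq\frac{(1+\psi)q}{1-q'}\,s_j\leq q's_j.\]
Hence $\tilde u_N\geq(1-q')^{\lceil N/b\rceil}$, and
\[\log\tilde u_N\geq-\frac{Nq}b\left(1+Cr^{1/2}\right)-Cq.\]
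Together with \eqref{eqq}, the two bounds prove the theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ald} D. Aldous, \emph{Probability approximations via the Poisson clumping heuristic}, Springer, 1989.
\bibitem{ALSW} J. Athreya, S. Lalley, J. Sapir and M. Wroten, \emph{Local geometry of random geodesics on negatively curved surfaces}, Ann. H. Lebesgue 4 (2021).
\bibitem{BJK} B. B\'ar\'any, N. Jurga and I. Kolossv\'ary, \emph{On the convergence rate of the chaos game}, Int. Math. Res. Not. (2023).
\bibitem{BS} L. Barreira and B. Saussol, \emph{Hausdorff dimension of measures via Poincar\'e recurrence}, Comm. Math. Phys. 219 (2001).
\bibitem{BPS} A. Basmajian, H. Parlier and J. Souto, \emph{Geometric filling curves on surfaces}, Bull. Lond. Math. Soc. 49 (2017).
\bibitem{Bel} D. Belius, \emph{Gumbel fluctuations for cover times in the discrete torus}, Probab. Theory Related Fields 157 (2013).
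\bibitem{Bow} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973).
\bibitem{BowLN} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).
\bibitem{BM} E. Broman and F. Mussini, \emph{Random cover times using the Poisson cylinder process}, ALEA Lat. Am. J. Probab. Math. Stat. 16 (2019).
\bibitem{CG} J.-R. Chazottes and S. Gou\"ezel, \emph{Optimal concentration inequalities for dynamical systems}, Comm. Math. Phys. 316 (2012).
\bibitem{CH} N. Chenavier and R. Hemsley, \emph{Extremes for the inradius in the Poisson line tessellation}, Adv. in Appl. Probab. 48 (2016).
\bibitem{DPR} A. Dembo, Y. Peres and J. Rosen, \emph{Brownian motion on compact manifolds: cover time and late points}, Electron. J. Probab. 8 (2003).
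\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, \emph{Cover times for Brownian motion and random walks in two dimensions}, Ann. of Math. 160 (2004).
\bibitem{Eag} G. K. Eagleson, \emph{Some simple conditions for limit theorems to be mixing}, Teor. Veroyatnost. i Primenen. 21 (1976).
\bibitem{GS} A. Galves and B. Schmitt, \emph{Inequalities for hitting times in mixing dynamical systems}, Random Comput. Dynam. 5 (1997).
\bibitem{Jan} S. Janson, \emph{Random coverings in several dimensions}, Acta Math. 156 (1986).
\bibitem{JT} N. Jurga and M. Todd, \emph{Cover times in dynamical systems}, Israel J. Math.
\bibitem{JT2} N. Jurga and M. Todd, \emph{Dynamical blanket times}, arXiv:2606.18926.
\bibitem{Kli} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974).
\bibitem{Mar} G. A. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.
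\bibitem{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem{Pat} G. P. Paternain, \emph{Geodesic flows}, Birkh\"auser, 1999.
\bibitem{Pic} J. Pickands III, \emph{Upcrossing probabilities for stationary Gaussian processes}, Trans. Amer. Math. Soc. 145 (1969).
\bibitem{Rou} J. Rousseau, \emph{Recurrence rates for observations of flows}, Ergodic Theory Dynam. Systems 32 (2012).
\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and integral geometry}, Springer, 2008.
\bibitem{Sha} S. Shaabanian, \emph{Cover time for countable Markov shifts}, arXiv:2604.12504.
\bibitem{Zhao} B. Zhao, \emph{Almost sure convergence of cover times for $\psi$-mixing systems}, preprint.
\end{thebibliography}

\end{document}
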